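\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\mathrm{ul}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\calclayout

\begin{document}
\title[NLS in the plane with non-decaying data]{Global well-posedness of nonlinear Schr\"odinger equations in the plane with non-decaying initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the focusing and the defocusing equation $i\partial_t u+\Delta u=\pm|u|^{p-1}u$ on $\R^2$, $1<p\le 2$, have a unique global solution for every initial datum in the uniformly local Sobolev space $H^s_{\ul}$, $s>2$. No decay, smallness or periodicity is assumed. The result extends to all gauge invariant nonlinearities with globally H\"older continuous derivative, and it covers large quasi-periodic data with arbitrary frequencies. The proof combines a local smoothing estimate whose weight moves with the mass of the solution, a pointwise cancellation in the exchange of mass between frequencies, and bilinear restriction estimates.
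\end{abstract}
\maketitle

\section{Introduction}
This article concerns the nonlinear Schr\"odinger equation in the plane with initial data which do not decay at infinity:
\begin{equation}\label{eq:NLS}
\left\{\begin{array}{cl}
i\partial_t u+\Delta u&=F(u),\quad (t,x)\in\R\times\R^2,\\
u(0)&=u_0.
\end{array}\right.
\end{equation}
Mass and energy are infinite for such data, and we use the uniformly local norms
\[
\|g\|_{(\ell)}=\sup_{x\in\R^2}\|g\|_{L^2(B(x,\ell))},\qquad \|g\|_{H^s_{\ul}}=\|\langle\nabla\rangle^s g\|_{(1)}.
\]
The space $H^s_{\ul}$ contains $C^k_b$ for $k>s$ and the modulation spaces $M^s_{r,q}$ for $1\le r\le\infty$, $1\le q\le2$. Our main result reads as follows.

\begin{theorem}\label{thm:Power}
Let $1<p\le2$, $s>2$, and $F(u)=\pm|u|^{p-1}u$. For every $u_0\in H^s_{\ul}(\R^2)$, equation \eqref{eq:NLS} has a unique solution $u\in L^\infty_{\mathrm{loc}}(\R;L^\infty\cap H^1_{\ul})$. Except possibly in the focusing case with $p=2$, the norm $\|u(t)\|_{L^\infty}$ grows at most polynomially in $t$.
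\end{theorem}

Even for the free evolution, no such $L^\infty$ bound holds when $s<2$. Indeed, for a bump function $\phi$, the functions $g_N=N^{-s}e^{-i|x|^2/4}\phi(x/N)$ are bounded in $H^s_{\ul}$, while $|e^{i\Delta}g_N(0)|\sim N^{2-s}$.

Global existence for bounded smooth data was posed as an open problem by Dodson--Soffer--Spencer \cite{DSS1}. They considered the cubic equation and solved the problem on the lattice and for a regularized nonlinearity, using local conservation laws. On the line, global solutions with slowly decaying data were constructed in \cite{DSS2}, by Schippa \cite{Schippa}, whose paper is the starting point of this work, and by Klaus \cite{Klaus1}. These arguments subtract finitely many Picard iterates to obtain a remainder of finite energy, which requires some decay. Non-decaying data on the line were recently treated by Kotani--Wang--Xu--Zhang \cite{KWXZ} (in $M^5_{\infty,1}$, both signs) and Klaus \cite{Klaus2} (in $M_{\infty,1}$, defocusing). Both proofs rest on the complete integrability of the one-dimensional cubic equation.

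In higher dimensions there are local results for algebraic nonlinearities in $M_{\infty,1}$ \cite{BO}, weakly nonlinear results for quasi-periodic data \cite{Xu}, and global results for periodic data or for perturbations of finite energy of a fixed background, see, e.g., \cite{Gerard}. We know of no earlier global result for arbitrary bounded smooth data and a power nonlinearity in dimension $d\ge2$. Our argument does not reach the cubic equation in the plane, for which the defocusing problem remains open.

\medskip

We prove Theorem \ref{thm:Power} for a class of nonlinearities. Suppose that $F(z)=f(|z|^2)z$ with $f$ real-valued, that $F\in C^1(\R^2;\R^2)$, and that for some $0<\theta\le1$
\begin{equation}\label{eq:F}
F'(0)=0,\qquad |F'(z)-F'(z')|\le C_F|z-z'|^\theta\quad(z,z'\in\mathbb C).
\end{equation}
This includes the powers above, with $\theta=p-1$, and saturable nonlinearities like $\pm|z|^2z/(1+|z|^2)$. The density of the potential energy is $G(z)=\int_0^{|z|^2}f$.

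To define a phase space which is preserved by the flow, fix a real $\varphi\in C^\infty(\R)$ with $\varphi=1$ on $(-\infty,3/2]$ and $\varphi=0$ on $[7/4,\infty)$. Let $\psi(\lambda)=\varphi(\lambda)-\varphi(\sqrt2\lambda)$. It will be important that $\operatorname{supp}\psi\subseteq(1,2)$. For real $N>0$ set
\[
P_{\le N}=\varphi(-\Delta/N^2),\qquad P_{>N}=1-P_{\le N},\qquad P_N=\psi(-\Delta/N^2),
\]
and let
\[
\|g\|_{Z^s}=\|P_{\le1}g\|_{(1)}+\sup_{N\ge1}N^{s-1}\|P_Ng\|_{(N)}.
\]
Thus each frequency is measured on the scale which it travels in unit time. For $2<s<3$ we have $H^s_{\ul}\hookrightarrow Z^s\hookrightarrow C_b^{s-2}\cap H^1_{\ul}$. Hence Theorem \ref{thm:Power} is contained in the following:

\begin{theorem}\label{thm:Main}
Suppose that $F$ is as above, $2<s\le2+\theta/8$, and $u_0\in Z^s$.
\begin{itemize}
\item[(A)] There is a solution $u\in L^\infty_{\mathrm{loc}}(\R;Z^s)\cap C(\R;C_b)$ to \eqref{eq:NLS}. On every bounded interval $I\ni0$ it is the only distributional solution in $L^\infty(I;L^\infty\cap H^1_{\ul})$.
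\item[(B)] If $\|u_0\|_{Z^s},\|\tilde u_0\|_{Z^s}\le\Lambda$ and $|t|\le T$, then $\|u(t)\|_{Z^s}\le C(\Lambda,T)$ and
\[
\|u(t)-\tilde u(t)\|_{L^\infty}\le C(\Lambda,T)\|u_0-\tilde u_0\|_{L^\infty}^{1-2/s}.
\]
\item[(C)] If $\theta<1$ or $G\ge0$, then $\|u(t)\|_{Z^s}\le(2+|t|+\|u_0\|_{Z^s})^C$ with $C=C(\theta,s,C_F)$.
\end{itemize}
\end{theorem}

No arithmetic condition is needed for quasi-periodic data:

\begin{corollary}\label{cor:AP}
If $u_0\in Z^s$ is almost periodic in the sense of Bohr, then so is $u(t)$ for all $t$. If $u_0(x)=U_0(\Xi x)$ with $U_0\in C^3(\mathbb T^n)$ and any $\Xi\in\R^{n\times2}$, then $u(t,x)=U(t,\Xi x)$ with $U\in C(\R\times\mathbb T^n)$.
\end{corollary}

We describe the proof. Waves of frequency $N$ collect energy from a ball of radius $N$ in unit time. This ball contains energy $N^2$, which may concentrate and produce amplitudes of size $N$. We have to show that such an event does not create still faster waves. There are three steps.

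First, gathering mass costs kinetic energy, so a ball of radius $\sqrt N$ holds mass at most $N$, and most of this mass moves slowly. We build the weight of a local smoothing estimate from this mass, in the manner of the interaction Morawetz and bilinear virial identities \cite{CKSTT,PV}. It follows that the part of $u$ at frequency $N$ behaves like a free wave on each of $J\ll N^{2/3}$ time intervals.

Secondly, we localize in the \emph{temporal} frequency. Trading space for time derivatives is a familiar device for rough nonlinearities \cite{Kato,Pecher}. Our observation is that the source term in the resulting mass identity vanishes pointwise when $t\mapsto u(t,x)$ is a uniform circular motion with arbitrary center, and that the distance to such motions is controlled by a quadratic null form. This replaces the resonance analysis which is available for polynomial nonlinearities.

Thirdly, the bilinear restriction theorem of Tao \cite{Tao}, in the mixed norm version of Candy \cite{Candy}, bounds the null form with a factor $J^{3/4}N^{-1/2}$. By the first step this is a negative power of $N$.

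The use of local energies on a scale set by the maximal speed has a precedent in the work of Fritz--Dobrushin \cite{FD} on infinite particle systems in the plane. That work also suggested our treatment of the focusing quadratic equation, where the lifespan is made to depend only on a density at large scales.

\medskip

\emph{Outline of the paper.} Section \ref{sec:Bilinear} contains the bilinear estimates. In Section \ref{sec:Smoothing} we set up a bootstrap argument and prove the local smoothing estimate. In Section \ref{sec:Mass} we show that the mass at high frequencies is almost conserved. In Section \ref{sec:Proof} we bound the local energy and prove Theorem \ref{thm:Main}.

\section{Notation and bilinear estimates}\label{sec:Bilinear}
We write $\cL=i\partial_t+\Delta$ and $\delta_bu(t)=u(t+b)-u(t)$. Sums over frequencies run through geometric sequences of ratio $2^{1/4}$, so that $P_{>N}=\sum_{M>N}P_M$.

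Convolution with an $L^1$ kernel is bounded for $\|\cdot\|_{(\ell)}$. Hence the usual Bernstein inequalities for derivatives hold in these norms. Moreover,
\begin{equation}\label{eq:Cover}
\|g\|_{(\ell)}\le\|g\|_{(\ell')}\lesssim\frac{\ell'}{\ell}\|g\|_{(\ell)}\qquad(\ell\le\ell'),
\end{equation}
and $\|g\|_{L^\infty}\lesssim N\|g\|_{(1)}$ if $N\ge1$ and $\hat g$ is supported in $\{|\xi|\lesssim N\}$. For real test functions $\omega$ we have the local mass identity
\begin{equation}\label{eq:MassId}
\frac{d}{dt}\int\omega|w|^2=2\int\nabla\omega\cdot\Im(\bar w\nabla w)+2\int\omega\,\Im(\bar w\,\cL w).
\end{equation}
For a solution to \eqref{eq:NLS} the last term vanishes. Taking for $\omega$ the square of a cutoff gives
\begin{equation}\label{eq:MassBound}
\|u(t)\|_{(\ell)}\le\|u_0\|_{(2\ell)}+\frac C\ell\int_0^t\|\nabla u(t')\|_{(\ell)}\,dt'.
\end{equation}

On a time interval of length at most one we use the norms
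\[
\|y\|_Y=\|y\|_{L^\infty_tL^2_x},\qquad\|y\|_X=\|y\|_Y+\|\cL y\|_{L^1_tL^2_x}.
\]

\begin{lemma}\label{lem:Bilinear}
Let $0<\eps<1/4$ and $N,\nu,J\ge1$.
\begin{itemize}
\item[(a)] If $\|A\|_Y\le\alpha$ and $\|\nabla A\|_Y\le N\alpha$, then $\|Ay\|^2_{L^2_{t,x}}\lesssim_\eps N^\eps\alpha^2\|y\|_Y\|y\|_X$.
\item[(b)] If $A$ has spatial frequencies $|\xi|\lesssim\mu$, and $y$ has spatial frequencies $|\xi|\ge M\gg\mu$, then
\[
\|Ay\|_{L^2_{t,x}}^2\lesssim\frac\mu M\|A\|_Y\|y\|_Y\big(\|A\|_Y\|y\|_X+\|A\|_X\|y\|_Y\big).
\]
\item[(c)] If $\|y_j\|_Y\le\alpha_j$ and $\|y_j\|_X\le J\alpha_j$ for $j=1,2$, then
\[
\|P_\nu(y_1\bar y_2)\|_{L^1_tL^2_x}\lesssim_\eps\nu^{-\frac12+\eps}J^{\frac34}\alpha_1\alpha_2.
\]
\end{itemize}
\end{lemma}
\begin{proof}
We use three known estimates for free waves $u_j=e^{it\Delta}g_j$ with $\|g_j\|_2=1$.
\begin{itemize}
\item Strichartz estimates: $\|u_1\|_{L^q_tL^r_x}\lesssim1$ if $\frac1q+\frac1r=\frac12$ and $q>2$.
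\item Bourgain's estimate \cite{Bourgain}: $\|u_1u_2\|^2_{L^2_{t,x}}\lesssim\mu/M$ for frequencies as in (b).
\item \cite[Theorem~1.2]{Candy} with $n=r=2$: if $\frac43<q\le2$, and $\hat g_1,\hat g_2$ are supported in squares of small fixed side length at distance $\sim1$, then $\|u_1u_2\|_{L^q_tL^2_x}\lesssim_q1$. By Galilean invariance the position of the squares plays no role.
\end{itemize}
Decompose both $g_j$ into frequency squares of side length $c\nu$. Only pairs at distance $\sim\nu$ contribute to $P_\nu(u_1\bar u_2)$. So scaling and Cauchy--Schwarz turn the third estimate into $\|P_\nu(u_1\bar u_2)\|_{L^q_tL^2_x}\lesssim\nu^{1-2/q}$, without support conditions.

If $\|y_j\|_Y\le\alpha_j$ and $\|y_j\|_X\le J\alpha_j$, we split time into $O(J)$ intervals on which $\|\cL y_j\|_{L^1L^2}\le\alpha_j$. By Duhamel's formula and Minkowski's inequality, the estimates for free waves hold for $y_j/\alpha_j$ on each interval. Summing an $L^q_t$ norm over the intervals costs $J^{1/q}$. This proves (b), and (c) follows by taking $q$ close to $4/3$. For (a) take $q>2$ close to $2$, and use $\|A\|_{L^\infty_tL^q_x}\lesssim N^{1-2/q}\alpha$.
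\end{proof}

A time difference removes the contribution of parallel waves from (c).

\begin{lemma}\label{lem:Null}
Let $N\ge1$ and $1\le J\le N^2$. Suppose that $\|y_j\|_Y+N^{-1}\|\nabla y_j\|_Y\le\alpha$ and $\|y_j\|_X\le J\alpha$ on $I$ for $j=1,2$. Then, on $I\cap(I-a)$,
\[
\|\delta_a(y_1\bar y_2)\|_{L^1_tL^2_x}\lesssim_\eps\langle aN^2\rangle\,N^{-\frac12+\eps}J^{\frac34}\alpha^2.
\]
\end{lemma}
\begin{proof}
For $P_{>N}(y_1\bar y_2)$ we sum Lemma \ref{lem:Bilinear}(c). The remaining part is at most $|a|\,\|P_{\le N}\partial_t(y_1\bar y_2)\|_{L^1L^2}$, and
\[
\partial_t(y_1\bar y_2)=i\nabla\cdot(\bar y_2\nabla y_1-y_1\nabla\bar y_2)-i(\bar y_2\,\cL y_1-y_1\overline{\cL y_2}).
\]
By Bernstein's inequality, the second term contributes $NJ\alpha^2\le N^{3/2}J^{3/4}\alpha^2$.

In the first term write $y_j=\sum_{M\ge N}y_{j,M}$, where $y_{j,N}=P_{\le N}y_j$ and $y_{j,M}=P_My_j$ for $M>N$. Only comparable values of $M$ interact. Up to constants, $y_{j,M}$ and $M^{-1}\nabla y_{j,M}$ satisfy the assumptions of Lemma \ref{lem:Bilinear}(c) with $\alpha N/M$ and $JM/N$ in place of $\alpha_j$ and $J$. Output frequencies $\lesssim1$ are handled by Bernstein's inequality. We obtain the bound
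\[
\sum_{1\le\nu\lesssim N}\nu^{\frac12+\eps}\sum_{M\ge N}M\Big(\frac{\alpha N}M\Big)^2\Big(\frac{JM}N\Big)^{\frac34}\lesssim N^{\frac32+\eps}J^{\frac34}\alpha^2.\qedhere
\]
\end{proof}

\section{Local smoothing on a non-decaying background}\label{sec:Smoothing}
\subsection{The a priori estimate and the bootstrap assumption}
Since $F$ is $C^1$ and mass-subcritical, each $u_0\in H^2(\R^2)$ gives rise to a global solution $u\in C(\R;H^2)\cap C^1(\R;L^2)$; see \cite{Kato} or \cite[Chapters~4--6]{Cazenave}. We shall bound these solutions independently of their mass and energy.

\begin{proposition}\label{prop:Apriori}
Let $2<s\le2+\theta/8$. There are $c_0,C>0$, depending only on $\theta,s,C_F$, with the following property. Let $u_0\in H^2$, $\Lambda\ge2$ and $\|u_0\|_{Z^s}\le\Lambda$. Suppose that $\theta<1$, or $G\ge0$, or
\begin{equation}\label{eq:Density}
\|u_0\|_{(\ell)}\le c_0\ell\quad\text{for all }\ell\ge\Lambda.
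\end{equation}
Then $\sup_{0\le t\le1}\|u(t)\|_{Z^s}\le\Lambda^C$.
\end{proposition}

The proof ends in Section \ref{sec:Proof}. We take $\eps>0$ small depending on $\theta$ and $s$, and then $R=\Lambda^{C_1}$ with $C_1\ge1/\eps$ large. We assume that on $I=[0,T]$, $T\le1$,
\begin{equation}\label{eq:Boot}
\|\nabla u(t)\|_{(R)}\le R^{1+\eps},\qquad\|P_Nu(t)\|_{(N)}\le(R/N)^{s-1}\quad\text{for all }N\ge R.
\end{equation}
Our aim is to improve both bounds by a factor $1/2$.

In Sections \ref{sec:Smoothing} and \ref{sec:Mass} we fix $N\ge R$ and set
\[
\eta=R/N\in[N^{-1},1].
\]
We write $a\lessapprox b$ if $a\le C'N^{C\eps}b$, where $C$ is absolute and $C'=C'(\eps,\theta,s,C_F)$. A \emph{cutoff} is a function $0\le\chi\le1$, supported in a ball of radius $O(N)$, with $|\nabla^j\chi|\lesssim_jN^{-j}$ for all $j$.

\begin{lemma}\label{lem:Basic}
On $I$ we have
\begin{gather}
\|u\|_{(\sqrt N)}\lessapprox\sqrt N,\qquad\|u\|_{(N)}+\|\nabla u\|_{(N)}\lessapprox N,\qquad\|u\|_{L^\infty}\lessapprox R,\label{eq:Basic1}\\
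\|F(u)\|_{(N)}\lessapprox NR^{1/2},\qquad\|\nabla F(u)\|_{(N)}\lessapprox NR.\label{eq:Basic2}
\end{gather}
If $|b|\le N^{\eps-2}$, then on $I_b=I\cap(I-b)$ we have
\begin{equation}\label{eq:Basic3}
\|\delta_bu\|_{(N)}+N^{-1}\|\nabla\delta_bu\|_{(N)}\lessapprox\eta.
\end{equation}
\end{lemma}
\begin{proof}
Since $\|u_0\|_{L^\infty}\lesssim R^\eps$, \eqref{eq:MassBound} gives $\|u\|_{(\sqrt R)}\lesssim R^{1/2+\eps}$. The first two bounds follow from this, \eqref{eq:Boot} and \eqref{eq:Cover}. Next, $\|P_Mu\|_{L^\infty}$ is $O(R^{1+\eps})$ for $1\le M\le R$ and $O(M(R/M)^{s-1})$ for $M\ge R$. This can be summed because $s>2$, which proves \eqref{eq:Basic1}.

The Gagliardo--Nirenberg inequality on unit squares yields
\[
\||u|^2\|_{(R)}\lesssim\|u\|_{(1)}\big(\|u\|_{(R)}+\|\nabla u\|_{(R)}\big)\lessapprox R^{3/2}.
\]
Now \eqref{eq:Basic2} follows from $|F'(z)|\lesssim1+|z|$. Finally, \eqref{eq:Boot} implies
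\begin{align*}
\|P_{>N}u\|_{(N)}+N^{-1}\|\nabla P_{>N}u\|_{(N)}&\lesssim\eta^{s-1},\\
\|\partial_tP_{\le N}u\|_{(N)}&\lesssim R\|\nabla u\|_{(N)}+\sum_{R\le M\le N}MN\Big(\frac RM\Big)^{s-1}+\|F(u)\|_{(N)}\lessapprox RN.
\end{align*}
These two bounds give \eqref{eq:Basic3}.
\end{proof}

In particular, for every cutoff $\chi$,
\begin{equation}\label{eq:Cutoff}
\|\cL(\chi u)-\chi F(u)\|_Y\lessapprox1,\qquad\|\cL(\chi u)\|_Y\lessapprox N^{3/2},\qquad\|\nabla(\chi u)\|_Y\lessapprox N.
\end{equation}

\subsection{A smoothing estimate with a moving weight}
Set $\|y\|_-=\|(N-\Delta)^{-1/2}y\|_Y$.

\begin{lemma}\label{lem:Smoothing}
Let $v=\chi u$ with a cutoff $\chi$, and let $\sqrt N\le\mu\le N$. On any subinterval of $I$, and for any $y\in C_tH^2\cap C_t^1L^2$,
\[
\|(P_{\le\mu}v)\,y\|^2_{L^2_{t,x}}\lessapprox\mu N\|y\|_-\|y\|_X+\mu N^{1/2}\|y\|_Y^2+\mu^2N^2\|y\|_-^2.
\]
\end{lemma}
\begin{proof}
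We have $\|v\|_{L^\infty}\lessapprox N$ and $\|P_{\le\mu}y\|_Y\lesssim\mu\|y\|_-$, so the last term accounts for $P_{\le\mu}y$. Write $P_{>\mu}y=\partial_1W_1+\partial_2W_2$ with $W_j=\partial_j\Delta^{-1}P_{>\mu}y$. By symmetry it is enough to treat $W=W_1$. Note that
\[
\|W\|_Y\lesssim\|y\|_-,\qquad\|\nabla W\|_Y\lesssim\|y\|_Y,\qquad\mu\|\cL W\|_{L^1L^2}+\|\nabla\cL W\|_{L^1L^2}\lesssim\|y\|_X.
\]
Let $\zeta(x)=\langle x/\sqrt N\rangle^{-4}$ and
\[
\Psi=\zeta\arctan(\mu x_1),\qquad\kappa=\mu\zeta\langle\mu x_1\rangle^{-2},\qquad\Theta=\Psi*|u|^2,\qquad D=\kappa*|u|^2.
\]
The kernel of $P_{\le\mu}$ is $O(\mu\kappa)$. Hence, by Cauchy--Schwarz,
\begin{equation}\label{eq:Pointwise}
|P_{\le\mu}v|^2\lesssim\mu D.
\end{equation}
By \eqref{eq:Basic1}, $\zeta*|u|^2\lessapprox N$ and $\zeta*|\nabla u|^2\lessapprox N^2$. Also $\nabla\Psi=\kappa e_1+O(N^{-1/2}\zeta)$ and $\kappa\le\mu\zeta$. Together with $\partial_t|u|^2=-2\nabla\cdot\Im(\bar u\nabla u)$ and Cauchy--Schwarz, this gives
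\begin{gather*}
|\Theta|\lessapprox N,\qquad D\lessapprox\mu N,\qquad|\nabla\Theta-De_1|\lessapprox N^{1/2},\\
|\partial_t\Theta|+|\partial_1^2\Theta|\lessapprox N(\mu D)^{1/2}+N,\qquad|\partial_1\partial_2\Theta|=\big|\partial_2\Psi*\partial_1|u|^2\big|\lessapprox N.
\end{gather*}
Integration by parts yields the momentum identity
\begin{align*}
\frac d{dt}\int\Theta\Im(\bar W\partial_1W)={}&2\Re\int\partial_1W\,\nabla\Theta\cdot\nabla\bar W+\int\partial_t\Theta\,\Im(\bar W\partial_1W)\\
&+\Re\int W\,\nabla\partial_1\Theta\cdot\nabla\bar W-\Re\int W\big(2\Theta\,\partial_1\overline{\cL W}+(\partial_1\Theta)\overline{\cL W}\big).
\end{align*}
We integrate in time and insert the above bounds:
\[
\iint D|\partial_1W|^2\lessapprox N\|y\|_-\|y\|_X+N^{1/2}\|y\|_Y^2+N\mu^{1/2}\|y\|_-\Big(\iint D|\partial_1W|^2\Big)^{1/2}.
\]
Young's inequality and \eqref{eq:Pointwise} finish the proof.
\end{proof}

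We use this to show that time differences of $u$ are close to free waves.

\begin{proposition}\label{prop:Forcing}
Let $\gamma=1/120$. For every cutoff $\chi$ and $|b|\le N^{\eps-2}$,
\[
\|\cL(\chi\delta_bu)\|_{L^2(I_b\times\R^2)}\lessapprox N^{\frac23-\gamma}.
\]
\end{proposition}
\begin{proof}
For the moment let $b$ be arbitrary. Set $y=\chi\delta_bu$ and $H=\|y\|_Y+\|\cL y\|_{L^2_{t,x}}$ on $I_b$, so that $\|y\|_X\le H$. Let $v=\tilde\chi u$, where $\tilde\chi$ is a cutoff which equals one on the support of $\chi$. We have
\[
|\chi\delta_bF(u)|\lesssim(1+|v|+|v(\cdot+b)|)|y|.
\]
A translation in time exchanges the last two terms and replaces $b$ by $-b$, without changing $H$. By \eqref{eq:Cutoff} we may therefore suppose that
\begin{equation}\label{eq:H}
H\lessapprox1+\|y\|_Y+\|vy\|_{L^2_{t,x}}.
\end{equation}
Also by \eqref{eq:Cutoff}, $\|\partial_t(\chi u)\|_-\lessapprox N$. Hence $\|y\|_-\lessapprox N|b|$.

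\smallskip
\emph{Step 1.} We claim that for $\sqrt N\le\nu\le N$ and $|b|\le\nu^{-2}$,
\begin{equation}\label{eq:FirstPass}
\|y\|_Y\lessapprox N/\nu,\qquad H\lessapprox H_0:=N^{7/3}\nu^{-5/3}.
\end{equation}
The first bound follows from $\|y\|_Y\lesssim\nu\|y\|_-+\nu^{-1}\|\nabla y\|_Y$. For the second let $\mu=(N\nu)^{1/3}$. We apply Lemma \ref{lem:Smoothing} to $P_{\le\mu}v$, and Lemma \ref{lem:Bilinear}(a) to $P_{>\mu}v$, which satisfies $\|P_{>\mu}v\|_Y\lessapprox N/\mu$. The result is
\[
\|vy\|_{L^2_{t,x}}^2\lessapprox\frac{\mu N^2}{\nu^2}(H+N^{1/2})+\frac{\mu^2N^4}{\nu^4}+\frac{N^3}{\mu^2\nu}H\lesssim H_0H+H_0^2.
\]
With \eqref{eq:H} this proves the claim.

\smallskip
\emph{Step 2.} Now let $|b|\le N^{\eps-2}$, so that $\|y\|_Y\lessapprox1$ and $\|y\|_-\lessapprox N^{-1}$. Choose
\[
\nu=N^{\frac23-3\gamma},\qquad\mu=N^{\frac23-\gamma},\qquad\mu_1=N^{\frac23+\gamma},\qquad M=N^{1-3\gamma}.
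\]
By \eqref{eq:H} it suffices to show $\|vy\|^2_{L^2_{t,x}}\lessapprox\mu H+\mu^2$. If $T\le2\nu^{-2}$, this follows from $\|v\|_{L^\infty}\lessapprox N$. So let $T>2\nu^{-2}$.

Lemma \ref{lem:Smoothing} gives the required bound for $(P_{\le\mu}v)y$. Since $\|P_{\le M}y\|_Y\lessapprox M/N$, Lemma \ref{lem:Bilinear}(a) gives
\[
\|P_{>\mu}v\cdot P_{\le M}y\|^2_{L^2_{t,x}}\lessapprox(N/\mu)^2(M/N)H=\mu H.
\]
It remains to consider $P_{>\mu}v\cdot P_{>M}y$. We work on $I_b\cap[0,T/2]$ and set
\[
v^\flat(t)=\nu^2\int_0^{\nu^{-2}}v(t+b')\,db'.
\]
On the other half of $I$ one averages backwards in time. By \eqref{eq:Cutoff} and \eqref{eq:FirstPass},
\[
\|\Delta v^\flat\|_Y=\|(\cL v)^\flat-i\nu^2\delta_{\nu^{-2}}v\|_Y\lessapprox\nu N.
\]
Split $P_{>\mu}v=A+A'$ with $A=(P_{\le\mu_1}-P_{\le\mu})(v-v^\flat)$. Then
\[
\|A'\|_Y\lessapprox N/\mu_1+\nu N/\mu^2\lesssim N^{\frac13-\gamma},
\]
so $A'$ contributes at most $N^{2/3-2\gamma}H$ by Lemma \ref{lem:Bilinear}(a). Moreover, $\|A\|_Y\lessapprox N^{1/3+\gamma}$. As $v-v^\flat$ is an average of time differences, \eqref{eq:FirstPass} for the cutoff $\tilde\chi$ gives $\|A\|_X\lessapprox N^{11/9+5\gamma}$. Lemma \ref{lem:Bilinear}(b) now yields
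\[
\|A\,P_{>M}y\|_{L^2_{t,x}}^2\lessapprox N^{\frac13+6\gamma}H+N^{\frac{11}9+10\gamma}\le\mu H+\mu^2.\qedhere
\]
\end{proof}

\section{Almost conservation of the mass at high frequencies}\label{sec:Mass}
\subsection{Cancellation along circles}
Let $h>0$. For $\psi_*\in C_c^\infty(\R\setminus\{0\})$, let $k_*$ be the Schwartz function with $\int k_*(\sigma)e^{-i\lambda\sigma}d\sigma=\psi_*(\lambda)$. We define the temporal multiplier
\[
Q_*U(t)=\int k_*(\sigma)U(t+h\sigma)\,d\sigma.
\]
It annihilates constants. For $\psi_*=\psi$ we write $k$ and $Q$. The next lemma does not use the equation.

\begin{lemma}\label{lem:Circle}
Let $U$ be bounded and measurable on $\R\times\R^2$, let $n\ge1$, and $\frac1r=1-\frac\theta2$. With all norms taken over the product of a fixed interval and a fixed ball,
\begin{align*}
\big\|\Im\big(\overline{QU}\,QF(U)\big)\big\|_{L^1_{t,x}}\lesssim_n{}&\big\||U|^\theta\,QU\,Q\bar U\big\|_{L^1_{t,x}}\\
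&+\Big(\sup_b\frac{\|\delta_bU\|_{L^\infty_tL^2_x}}{\langle b/h\rangle^n}\Big)^\theta\sup_{a,b,c}\frac{\|\delta_a(\delta_bU\,\overline{\delta_cU})\|_{L^1_tL^r_x}}{(\langle a/h\rangle\langle b/h\rangle\langle c/h\rangle)^n}.
\end{align*}
\end{lemma}
\begin{proof}
We may take $h=1$. We prove a pointwise bound, so we fix $x$, omit it from the notation, and consider $t=0$. With $m=n+2$ let
\begin{gather*}
g=\int\langle b\rangle^{-m}|\delta_bU(0)|\,db,\\
\cB_b=\iint\langle a\rangle^{-m}\langle c\rangle^{-m}\big|\delta_a(\delta_bU\,\overline{\delta_cU})(0)\big|\,da\,dc,\qquad\cB=\int\langle b\rangle^{-m}\cB_b\,db.
\end{gather*}
Let $\Gamma(\zeta)=F(U(0)+\zeta)-F(U(0))-F'(U(0))\zeta$. By \eqref{eq:F},
\begin{equation}\label{eq:Gamma}
|\Gamma(\zeta)-\Gamma(\zeta')|\lesssim(|\zeta|+|\zeta'|)^\theta|\zeta-\zeta'|.
\end{equation}
For a bounded function $V$ on $\R$ define
\[
\cT(V)=\Im\Big(\overline{QV(0)}\int k(\sigma)\,\Gamma\big(V(\sigma)-V(0)\big)\,d\sigma\Big).
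\]
Since $\partial_zF$ is real, we have at $t=0$
\begin{equation}\label{eq:Paralin}
\Im\big(\overline{QU}\,QF(U)\big)=\Im\big(\partial_{\bar z}F(U)\,\overline{QU}\,Q\bar U\big)+\cT(U).
\end{equation}
The first term on the right gives the first term in the lemma. We estimate $\cT(U)$ in three steps.

\smallskip
\emph{Step 1: $\cT(V)=0$ for $V(\sigma)=We^{-i\lambda\sigma}$, where $W\in\mathbb C$ and $\lambda\in\R$.} If $\lambda\notin(1,2)$, then $QV=0$. Let $\lambda\in(1,2)$. Then $\psi(j\lambda)=0$ for all integers $j\neq1$. In particular $Q\bar V=0$, so the affine part of $\Gamma$ does not contribute. Moreover, $Q$ retains only the first harmonic of the periodic function $F(z_0+V)$, where $z_0=U(0)-W$. Hence
\begin{align*}
\cT(V)&=\frac{\psi(\lambda)^2}{2\pi}\int_0^{2\pi}\Im\big(\overline{We^{i\phi}}\,F(z_0+We^{i\phi})\big)\,d\phi\\
&=\frac{\psi(\lambda)^2}{4\pi}\int_0^{2\pi}\partial_\phi\,G(z_0+We^{i\phi})\,d\phi=0.
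\end{align*}

\smallskip
\emph{Step 2: frequencies in the band.} Choose $\tilde\psi\in C_c^\infty((1,2))$ which equals one near $\operatorname{supp}\psi$, and let $z=\tilde QU$. Then
\begin{equation}\label{eq:zRep}
z(t+\sigma)=\int\tilde k(b-\sigma)\,\delta_bU(t)\,db,\qquad|\tilde k(b-\sigma)|\lesssim\langle\sigma\rangle^m\langle b\rangle^{-m}.
\end{equation}
Thus $Z:=\sup_\sigma\langle\sigma\rangle^{-m}|z(\sigma)|\lesssim g$. The function $t\mapsto z(t+\sigma)\overline{z(t+\sigma')}$ has spectrum in $[-1,1]$. Its derivative is therefore an integral of its differences $\delta_a$ against a fixed Schwartz function of $a$. With \eqref{eq:zRep} we obtain
\[
\mathfrak n(\sigma,\sigma'):=z'(\sigma)\overline{z(\sigma')}+z(\sigma)\overline{z'(\sigma')}=O\big(\langle\sigma\rangle^m\langle\sigma'\rangle^m\cB\big).
\]
We may suppose $Z>0$. Choose $\sigma_0$ with $|z(\sigma_0)|=\langle\sigma_0\rangle^mZ$, and let $\beta=-\overline{z'(\sigma_0)}/\overline{z(\sigma_0)}$. Then
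\[
z'(\sigma)-\beta z(\sigma)=\frac{\mathfrak n(\sigma,\sigma_0)}{\overline{z(\sigma_0)}},\qquad\Re\beta=-\frac{\mathfrak n(\sigma_0,\sigma_0)}{2|z(\sigma_0)|^2}=O(\cB/Z^2).
\]
Consequently $|z'(\sigma)-i(\Im\beta)z(\sigma)|\lesssim\langle\sigma\rangle^m\cB/Z$. So $V(\sigma)=z(0)e^{i\sigma\Im\beta}$ satisfies $|V|\le Z$ and $|z-V|(\sigma)\lesssim\langle\sigma\rangle^{m+1}\cB/Z$. By Step 1 and \eqref{eq:Gamma},
\[
|\cT(z)|=|\cT(z)-\cT(V)|\lesssim Z^{1+\theta}\,\cB/Z\lesssim g^\theta\cB.
\]

\smallskip
\emph{Step 3: frequencies outside the band.} Let $y=U-z$. The spectrum of $y$ has a fixed positive distance from that of $QU$. Hence the spectrum of $\Pi_\sigma=\delta_\sigma y\cdot\overline{QU}$ avoids a fixed neighborhood of zero. Let $k_0$ be a Schwartz function with integral one and spectrum in this neighborhood. Then $\Pi_\sigma(0)=-\int k_0(a)\delta_a\Pi_\sigma(0)\,da$. We insert \eqref{eq:zRep} and $QU=\int k(c)\delta_cU\,dc$ to find
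\[
|\Pi_\sigma(0)|\lesssim\cB_\sigma+\langle\sigma\rangle^m\cB.
\]
Since $Qz=QU$, \eqref{eq:Gamma} gives
\[
|\cT(U)-\cT(z)|\lesssim\int|k(\sigma)|\big(|\delta_\sigma U(0)|+\langle\sigma\rangle^mg\big)^\theta\big(\cB_\sigma+\langle\sigma\rangle^m\cB\big)\,d\sigma.
\]
The bounds of Steps 2 and 3 hold at every $(t,x)$. We integrate them and apply the inequalities of H\"older and Minkowski.
\end{proof}

\subsection{The source term in the local mass identity}
We return to the solution $u$ satisfying \eqref{eq:Boot}.

\begin{proposition}\label{prop:Source}
Let $\delta=\theta/160$. Let $\omega$ be a real test function with $|\omega|\le1$, supported in a ball of radius $2N$. For all $t\in I$,
\[
\Big|\int_0^t\!\int\omega\,\Im\big(\overline{P_Nu}\,P_NF(u)\big)\Big|\lessapprox N^{-\delta}\eta^{2+\frac\theta4}+\|\nabla\omega\|_{L^\infty}\,\eta^s.
\]
\end{proposition}
\begin{proof}
Since $\eta\ge N^{-1}$, errors of size $\eta^2N^{-1/3}$ are acceptable. Set
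\[
h=N^{-2},\qquad h'=N^\eps h,\qquad I'=[2h',T-2h'],\qquad U=1_I\,u.
\]
The interval $I'$ may be empty. By \eqref{eq:Basic2}, $\|P_NF(u)\|_{(N)}\lessapprox R$. So $I\setminus I'$ contributes $\lessapprox h'\eta R\lessapprox\eta^2/N$, and we only need to consider times in $I'$. The kernels of our temporal multipliers decay rapidly on the scale $h$. Thus time shifts larger than $h'$ only produce errors $O(N^{-100})$.

\smallskip
\emph{Step 1: from spatial to temporal frequencies.} Let $\chi$ be a cutoff which equals one on a given ball of radius $2N$, and let $v=\chi u$. For $t\in I'$ set
\[
e(t)=\int_{|b|\le h'}\|\cL\delta_bv(t)\|_{L^2}\,db.
\]
Lemma \ref{lem:Basic}, \eqref{eq:Cutoff} and Proposition \ref{prop:Forcing} give
\[
\|e\|_{L^\infty(I')}\lessapprox hR,\qquad\|e\|_{L^2(I')}\lessapprox N^{-4/3}.
\]
For $|b|\le h'$ we freeze $\cL v$ at time $t$ in Duhamel's formula:
\[
\big\|v(t+b)-e^{ib\Delta}v(t)+(e^{ib\Delta}-1)\Delta^{-1}\cL v(t)\big\|_{L^2}\le e(t).
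\]
Let $\psi_*\in C_c^\infty(\R\setminus\{0\})$ and $P_*=\psi_*(-h\Delta)$. Integration against $h^{-1}k_*(b/h)$ yields
\begin{equation}\label{eq:Compare}
\big\|\chi Q_*U(t)-P_*v(t)+P_*\Delta^{-1}\cL v(t)\big\|_{L^2}\lesssim e(t)+N^{-100}.
\end{equation}
For $\psi_*(\lambda)=\psi(-\lambda)$ we have $P_*=0$ and $\overline{Q_*U}=Q\bar U$. Hence
\begin{equation}\label{eq:WrongSign}
\|\chi Q\bar U\|_{L^2(I'\times\R^2)}\lessapprox N^{-4/3}.
\end{equation}
For general $\psi_*$, \eqref{eq:Basic2} and \eqref{eq:Cutoff} give $\|P_*\Delta^{-1}\cL v\|_{L^2}\lessapprox hR$. If $K_*$ denotes the kernel of $P_*$, then
\[
[P_*,\chi]u(x)=\int K_*(x-x')\big(\chi(x')-\chi(x)\big)\big(u(x')-u(x)\big)dx'+u(x)P_*\chi(x).
\]
The $L^2$ norm of this is $\lesssim N^{-3}\|\nabla u\|_{(N)}+N^{-100}\lessapprox h$. Since the ball was arbitrary, \eqref{eq:Compare} implies
\begin{equation}\label{eq:Compare2}
\|Q_*U-P_*u\|_{(N)}\lessapprox hR=\eta/N\quad\text{on }I'.
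\end{equation}

Let $w=QU$ and $d=w-P_Nu$, so that $\|d\|_{(N)}\lessapprox\eta/N$. On $I'$ we have $\cL w=QF(U)+O(N^{-100})$, where the error comes from the endpoints of $I$. By \eqref{eq:Basic1} and \eqref{eq:Basic3}, $\|\cL w\|_{(N)}\lessapprox R$. For $\psi_*(\lambda)=\lambda\psi(\lambda)$ we have
\[
\Delta d=\cL w-h^{-1}(Q_*U-P_*u).
\]
Hence $\|\Delta d\|_{(N)}\lessapprox R$ by \eqref{eq:Compare2}, and
\[
\|\nabla d\|_{(N)}\lesssim N\|d\|_{(N)}+N^{-1}\|\Delta d\|_{(N)}\lessapprox\eta.
\]
Now integrate \eqref{eq:MassId} over $I'\cap[0,t]$, once for $w$ and once for $P_Nu$, and subtract. By \eqref{eq:Boot}, the boundary terms differ by $\lessapprox\eta^2/N$, and the flux terms differ by
\[
\lessapprox\|\nabla\omega\|_{L^\infty}(\eta^s+\eta^2/N)\lesssim\|\nabla\omega\|_{L^\infty}\eta^s.
\]
It therefore remains to bound $\Im(\overline{QU}\,QF(U))$ in $L^1(I'\times\Omega)$, where $\Omega$ is a ball of radius $2N$. Let $\chi=1$ on $\Omega$.

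\smallskip
\emph{Step 2: the null form.} We apply Lemma \ref{lem:Circle} with $n$ large depending on $\eps$. By \eqref{eq:Basic1}, \eqref{eq:Basic3} and \eqref{eq:WrongSign}, its first term is
\[
\lessapprox R\,\eta\,N^{-4/3}=\eta^2N^{-1/3}.
\]
In the suprema only $|a|,|b|,|c|\le h'$ matter, since $|U|\lessapprox N$. The first supremum is $\lessapprox\eta$ by \eqref{eq:Basic3}.

For the second, we apply Lemma \ref{lem:Null} to $\chi\delta_bu$ and $\chi\delta_cu$ on $[h',T-h']$. By \eqref{eq:Basic3} and Proposition \ref{prop:Forcing}, we may take $\alpha\lessapprox\eta$ and $J=N^{2/3-\gamma}/\eta\le N^2$. Thus $\mathcal N=\delta_a(\delta_bU\,\overline{\delta_cU})$ satisfies on $I'\times\Omega$
\[
\|\mathcal N\|_{L^1_tL^2_x}\lessapprox\eta^{\frac54}N^{-\frac{3\gamma}4},\qquad\|\mathcal N\|_{L^1_tL^1_x}\lessapprox\eta^2.
\]
By H\"older's inequality, $\|\mathcal N\|_{L^1_tL^r_x}\lessapprox\eta^{2-3\theta/4}N^{-3\gamma\theta/4}$. We multiply by $\eta^\theta$ and note that $3\gamma\theta/4=\delta$.
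\end{proof}

\section{Solving the nonlinear Schr\"odinger equation with non-decaying initial data}\label{sec:Proof}
\subsection{The local energy}
We still assume \eqref{eq:Boot}, and we set
\[
K(t)=\sup_{0\le t'\le t}\|\nabla u(t')\|_{(R)}^2.
\]
When $G$ has no sign, we control it through the kinetic energy which is needed to gather mass. The test function below solves a Hamilton--Jacobi equation, as in the dual form of the Benamou--Brenier formula \cite{BB}.

\begin{lemma}\label{lem:Potential}
Suppose that $\theta<1$, or that \eqref{eq:Density} holds with $c_0$ sufficiently small. Then, for $t\in I$ and $x_0\in\R^2$,
\[
\int_{B(x_0,2R)}|G(u(t))|\le\tfrac12K(t)+\Lambda^CR^2,\qquad C=C(\theta,s,C_F).
\]
\end{lemma}
\begin{proof}
We have $\|u_0\|_{(\ell)}^2\le\varrho\ell^2$ for $\ell\ge\Lambda$, with $\varrho=C\Lambda^2$ if $\theta<1$ and $\varrho=c_0^2$ if $\theta=1$. Let $S_j$ be the unit lattice squares which meet $B(x_0,2R)$, with centers $x_j$, and let $m_j=\int_{S_j}|u(t)|^2$. We claim that
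\begin{equation}\label{eq:Transport}
\sum_jm_j^2\lesssim\varrho K(t)+\varrho^2\Lambda^4R^2.
\end{equation}
Set $a_j=m_j/(32\varrho)$. The squares with $a_j<\Lambda^2$ are covered by the last term, and we discard them. With the remaining ones define
\[
\Phi(t',x)=\max_j\Big(a_j-\frac{|x-x_j|^2}{4(2-t')}\Big)_+,\qquad0\le t'\le t.
\]
This function is Lipschitz and satisfies $\partial_{t'}\Phi+|\nabla\Phi|^2=0$ almost everywhere. Since $m_j\lesssim R^{1+2\eps}$ and $R$ is large, it is supported in $B(x_0,4R)$. By the continuity equation,
\[
\frac d{dt'}\int\Phi|u|^2=\int\big(2\nabla\Phi\cdot\Im(\bar u\nabla u)-|\nabla\Phi|^2|u|^2\big)\le\int_{B(x_0,4R)}|\nabla u|^2\lesssim K(t).
\]
On $S_j$ we have $\Phi(t)\ge a_j/2$. Therefore
\[
\tfrac12\sum_ja_jm_j\le\sum_ja_j\|u_0\|^2_{(\sqrt{8a_j})}+CK(t)\le\tfrac14\sum_ja_jm_j+CK(t),
\]
which proves \eqref{eq:Transport}.

By the inequalities of Gagliardo--Nirenberg and Young, for any $\kappa>0$,
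\[
\int_{S_j}|G(u)|\le Cm_j\|u\|_{H^1(S_j)}^\theta\le\kappa\|u\|_{H^1(S_j)}^2+C_\kappa m_j^{2/(2-\theta)}.
\]
We fix $\kappa$ small and sum over all $j$, using $\|u\|_{(R)}\lesssim\Lambda R$ from \eqref{eq:MassBound}. If $\theta=1$, the lemma follows from \eqref{eq:Transport} for small $c_0$. If $\theta<1$, we first use $m^{2/(2-\theta)}\le(c/\varrho)m^2+(\varrho/c)^C$ with $c$ small.
\end{proof}

We can now close the bootstrap argument.

\begin{proof}[Proof of Proposition \ref{prop:Apriori}]
The quantities $\|\nabla u\|_{(R)}$ and $\sup_{N\ge R}N^{s-1}\|P_Nu\|_{(N)}$ are continuous in time, because $u\in C(\R;H^2)$. At $t=0$, \eqref{eq:Boot} holds with a factor $1/2$ if $C_1$ is large. We show that \eqref{eq:Boot} on $[0,T]$ implies the same bounds with a factor $1/2$. Then \eqref{eq:Boot} holds on $[0,1]$, and Lemma \ref{lem:Basic} gives $\|u\|_{Z^s}\lesssim R^{s+1}$, as required. We choose $\eps$ so small that every loss $N^{C\eps}$ above satisfies $C\eps\le\frac12\min(\delta,s-2)$.

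\smallskip
\emph{High frequencies.} Let $N\ge R$. Apply \eqref{eq:MassId} to $P_Nu$, where $\omega\ge0$ equals one on a ball of radius $N$ and $|\nabla\omega|\lesssim N^{-1}$. By Bernstein's inequality the flux term is $O(\|P_Nu\|_{(N)}^2)$. Note that $\eta^s/N\le N^{-3/4}\eta^{9/4}$ and $2s-2\le2+\theta/4$. Proposition \ref{prop:Source} thus gives
\[
\|P_Nu(t)\|_{(N)}^2\lesssim\big(\Lambda^2R^{2-2s}+R^{-\delta/2}\big)\eta^{2s-2}+\int_0^t\|P_Nu\|^2_{(N)}\,dt'.
\]
Gronwall's lemma improves the second bound in \eqref{eq:Boot}.

\smallskip
\emph{Energy.} Let $\omega(x)=\omega_0((x-x_0)/R)$, where $0\le\omega_0\le1$ is smooth, equals one on $B(0,1)$, and is supported in $B(0,2)$. Then
\begin{equation}\label{eq:Energy}
\frac d{dt}\int\omega\big(|\nabla u|^2+G(u)\big)=2\Im\int\overline{(F(u)-\Delta u)}\,\nabla\omega\cdot\nabla u.
\end{equation}
By Lemma \ref{lem:Basic} with $N=R$, the term with $F(u)$ is $O(R^2)$. The other term cannot be bounded at fixed times, since \eqref{eq:Boot} does not control $3/2$ derivatives. We express it through the mass fluxes of the functions $P_Nu$.

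By scaling, $\lambda=c\int_0^\infty N^2\psi(\lambda/N^2)^2\frac{dN}N$ for $\lambda>0$, with a constant $c>0$. Hence
\[
-\Delta=-\Delta\,m_0(-\Delta/R^2)+c\int_R^\infty N^2P_N^2\,\frac{dN}N,
\]
where $m_0$ is smooth, equals one on $[0,1]$, and vanishes on $[2,\infty)$. The first operator contributes $O(K(t))$ to \eqref{eq:Energy}. For the second we move one factor $P_N$ across $\nabla\omega$:
\[
\Im\int\overline{P_N^2u}\,\nabla\omega\cdot\nabla u=\int\nabla\omega\cdot\Im\big(\overline{P_Nu}\,\nabla P_Nu\big)+O\big(N^{-1}R^{-2}\|P_Nu\|_{(R)}\|\nabla u\|_{(R)}\big).
\]
The time integral of the main term is estimated by \eqref{eq:MassId}, \eqref{eq:Boot} and Proposition \ref{prop:Source}. So the contribution of all $N\ge R$ to the time integral of \eqref{eq:Energy} is
\[
\lesssim\int_R^\infty N^2\Big(\eta^{2s-2}+N^{C\eps}R^{-1}\eta^s+N^{-1}R^{\eps-1}\eta^{s-1}\Big)\frac{dN}N\lesssim R^2.
\]
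The initial value of the local energy is $O(\Lambda^3R^2)$. We use either $G\ge0$ or Lemma \ref{lem:Potential}, and take the supremum over $x_0$ and over earlier times. This gives
\[
K(t)\lesssim\Lambda^CR^2+\int_0^tK(t')\,dt'.
\]
Hence $K\lesssim\Lambda^CR^2$, which is at most $\frac14R^{2+2\eps}$ if $C_1$ is large.
\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorem \ref{thm:Main}]
By time reversal it is enough to consider $t\ge0$.

\smallskip
\emph{Existence on $[0,1]$.} Let $\phi$ be a Schwartz function with $\phi(0)=1$ and with $\hat\phi$ supported in $B(0,1/10)$. The functions $u_0^n=\phi(\cdot/n)P_{\le n}u_0$ belong to $H^2$ and converge locally uniformly to $u_0$. Uniformly in $n$ and $\ell$, they satisfy
\[
\|u_0^n\|_{Z^s}\lesssim\|u_0\|_{Z^s},\qquad\|u_0^n\|_{(\ell)}\lesssim\|u_0\|_{(\ell)}.
\]
Suppose that $u_0\in Z^s$ satisfies the assumptions of Proposition \ref{prop:Apriori} other than $u_0\in H^2$, with $c_0$ reduced by a constant factor. Then the solutions $u^n$ are bounded by $\Lambda^C$ in $L^\infty([0,1];Z^s)$. They are therefore bounded in $C_b^{s-2}$, and $\partial_tP_{\le N}u^n$ is uniformly bounded for each $N$. So they are uniformly equicontinuous in $(t,x)$. A subsequence converges locally uniformly to a solution $u\in C([0,1];C_b)$ with $\|u(t)\|_{Z^s}\le\Lambda^C$.

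\smallskip
\emph{Global existence and} (C). The function $\lambda^{2/\theta}u(\lambda^2t,\lambda x)$ solves \eqref{eq:NLS} with the nonlinearity $\lambda^{2+2/\theta}F(\lambda^{-2/\theta}z)$. This change preserves $C_F$ and the sign of $G$. It alters the $Z^s$ norm by at most a power of $\lambda+\lambda^{-1}$. If $\theta<1$ or $G\ge0$, the choice $\lambda=\langle T\rangle^{1/2}$ gives a solution on $[0,T]$ which satisfies (C).

In the remaining case we take $\lambda$ small, depending on $\|u_0\|_{Z^s}$, to arrange $\|u_0\|_{L^\infty}\le c_1\ll c_0$. Suppose that $u$ has been constructed on $[0,j]$ with $\|u(t)\|_{Z^s}\le\Lambda_j$. By \eqref{eq:MassBound} and \eqref{eq:Cover},
\[
\|u(j)\|_{(\ell)}\le4c_1\ell+Cj\Lambda_j\le5c_1\ell\qquad\text{for }\ell\ge Cj\Lambda_j/c_1.
\]
So $u(j)$ satisfies \eqref{eq:Density} with a larger $\Lambda$, and $u$ extends to $[0,j+1]$. By induction $u$ is global, with bounds which depend only on $T$ and $\|u_0\|_{Z^s}$.

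\smallskip
\emph{Uniqueness and} (B). Let $u,\tilde u\in L^\infty([0,T];L^\infty\cap H^1_{\ul})$ be solutions, and let $d=u-\tilde u$. Then $|\cL d|\lesssim|d|$. We apply \eqref{eq:MassId} to $P_{\le N}d$ with a weight on the scale $N\ge1$. Its right-hand side is $O(\|d\|_{(N)}^2)$, and Gronwall's lemma gives
\begin{equation}\label{eq:Difference}
\sup_{t\le T}\|d(t)\|_{(N)}\lesssim\|d(0)\|_{(N)}+\sup_{t\le T}\|P_{>N}d(t)\|_{(N)}.
\end{equation}
The last term is bounded uniformly in $N$, since $\|P_{>N}d\|_{(N)}\lesssim N^{-1}\|\nabla d\|_{(N)}\lesssim\|\nabla d\|_{(1)}$. If $d(0)=0$, we let $N\to\infty$ and find $d\in L^\infty_tL^2_x$. Then Duhamel's formula in $L^2$ and Gronwall's lemma give $d=0$.

If both solutions are bounded in $Z^s$, the last term in \eqref{eq:Difference} is $O(N^{1-s})$. By Bernstein's inequality,
\[
\|d(t)\|_{L^\infty}\lesssim N\|d(t)\|_{(N)}+N^{2-s}\lesssim N^2\|d(0)\|_{L^\infty}+N^{2-s}.
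\]
For $0<\|d(0)\|_{L^\infty}\le1$ we choose $N=\|d(0)\|_{L^\infty}^{-1/s}$. For larger differences (B) is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:AP}]
The flow commutes with translations, and by (B) it is uniformly continuous in $L^\infty$ on bounded subsets of $Z^s$. So the translates of $u(t)$ are precompact in $C_b$ whenever those of $u_0$ are. This is Bochner's criterion for almost periodicity.

For the second claim, let $u^\alpha$ be the solution with datum $U_0(\alpha+\Xi x)$, $\alpha\in\mathbb T^n$, and set $U(t,\alpha)=u^\alpha(t,0)$. This function is continuous by (A) and (B). Uniqueness gives $u(t,x)=U(t,\Xi x)$.
\end{proof}

\end{document}
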